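\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\title{Holomorphic Lefschetz fibrations\\ with prescribed singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}

Korkmaz and Ozbagci \cite{KO} showed that a differentiable Lefschetz fibration of genus $g$ with exactly one critical point exists if and only if $g\geq 3$. Meyer \cite{Me} showed that, for each $g\geq 3$, every multiple of $4$ is the signature of a surface bundle of genus $g$ over a surface. Both theorems come from relations in the mapping class group and provide no complex structures. We study the corresponding problem for holomorphic fibrations.

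We prove that, for every $g\geq 3$, the numbers of singular fibers of the various types in a holomorphic Lefschetz fibration are subject to no restriction. For $g\geq 27$ we also realize every sufficiently large signature which is allowed by topology. The genus of the base is not prescribed.

The notation and the standard facts are collected in \S\ref{s11}, and the results are stated in \S\ref{s12}.

\subsection{Fibered surfaces and the Satake compactification}\label{s11}

We work over $\bC$ and fix $g\geq 3$. The mapping class group of genus $g$ is denoted by $\Gamma_g$.

\vskip 3mm
\noindent{\bf Fibered surfaces}
\vskip 3mm

A {\it fibered surface} is a relatively minimal morphism $f:X\to B$ from a smooth projective surface onto a smooth connected curve, whose general fiber is a curve of genus $g$. A smooth family over a Zariski open subset of $B$ has a unique completion to a fibered surface. Each $b\in B$ has a {\it monodromy} $\mu_b$, which is a conjugacy class in $\Gamma_g$.

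A {\it Lefschetz fiber} is a reduced fiber whose only singularity is one node. It has {\it type} $0$ if it is irreducible, and {\it type} $i$ ($1\leq i\leq g/2$) if its components have genera $i$ and $g-i$. If all singular fibers of $f$ are Lefschetz fibers, then $f$ is a {\it holomorphic Lefschetz fibration}. If $f$ is non-isotrivial and has no singular fiber, it is a {\it Kodaira fibration}.

The monodromy determines the topological type of a degeneration \cite[Th.~7.2]{MM}. In particular, a fiber is smooth if and only if $\mu_b$ is trivial, and it is a Lefschetz fiber of type $i$ if and only if $\mu_b$ is the right-handed Dehn twist along a curve of that type. The class $\mu_b$ has finite order if and only if the moduli map sends $b$ into $M_g$, and then it is represented by an automorphism of the limit curve. If $\mu_b$ has order two, and the quotient by this involution has genus $h$, we speak of an {\it involution fiber of quotient genus $h$}.

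\vskip 3mm
\noindent{\bf The Satake compactification}
\vskip 3mm

Let $Y$ be the normalization of the closure of the Jacobian locus in the Satake compactification of $A_g$ (\cite{Ba}, \cite[Chap.~2]{HM}). It is a normal projective variety which contains $M_g$, and $Y\setminus M_g$ has codimension two. There is a morphism $\overline{M}_g\to Y$, and the image of a stable curve in the Satake compactification of $A_g$ is the Jacobian of its normalization. The Hodge class $\lambda$ descends to an ample $\bQ$-line bundle on $Y$.

We write $\lambda(f)\in\bQ$ for the degree of the pull-back of $\lambda$ by the moduli map $B\to Y$. For a holomorphic Lefschetz fibration with $n$ singular fibers, $\lambda(f)$ is an integer and
\begin{equation}\label{sign}
{\rm Sign}(X)=4\lambda(f)-n .
\end{equation}
The resulting congruence ${\rm Sign}(X)\equiv -n \pmod 4$ also holds for differentiable Lefschetz fibrations (cf.\ \cite{Sm}).

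\subsection{The main results}\label{s12}

We have three results, which we describe in (A), (B) and (C).

\medskip

{\bf (A)} \ Holomorphic fibrations with few singular fibers have been studied mainly over bases of genus $0$ and $1$. Over $\bP^1$, a non-isotrivial semistable fibration of genus at least two has at least five singular fibers (\cite{Be}, \cite{Tan}). Over an elliptic curve, Castorena, Mendes Lopes and Pirola \cite{CMP} found semistable fibrations with one singular fiber. Catanese, Corvaja and Zannier \cite{CCZ} found one of genus $9$ whose singular fiber is irreducible with four nodes, and showed that at least three nodes are necessary over such a base. They also draw attention to the question of which factorizations in $\Gamma_g$ come from holomorphic fibrations. We know of no earlier holomorphic example with a single critical point, over any base.

\vskip 3mm
\noindent{\bf Main Theorem I} (Th.~\ref{thmA}) \ Let $g\geq 3$, and let $n_0,\dots,n_{[g/2]}$ be non-negative integers. There exists a holomorphic Lefschetz fibration of genus $g$ which has exactly $n_i$ singular fibers of type $i$ for every $i$. In particular, there is one with exactly one critical point, of any given type.
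\vskip 3mm

The range $g\geq 3$ is optimal, because $n_0+2n_1\equiv 0\pmod{10}$ in genus two \cite{Ma}.

The classical way to avoid singular fibers is to cut $Y$ by general hyperplanes (\cite{HM}, \cite{Ca}). A linear section through a boundary point, however, usually has many branches there, and each branch gives a singular fiber. To isolate one branch we construct, at suitable symmetric boundary points, maps from the {\it smooth} germ $(\bC^2,0)$ to $Y$ (\S\ref{s4}). On such a germ every branch is defined by one equation. We place these germs on projective surfaces (\S\ref{s5}), and obtain fibrations with one Lefschetz fiber and some involution fibers. The latter are then removed (\S\ref{s3}).

\medskip

{\bf (B)} \ Kodaira \cite{Ko} and Atiyah \cite{At} constructed the first Kodaira fibrations. Their signatures are positive multiples of $4$. Constructions by branched coverings usually need a base change of large degree, so it is hard to control which multiples occur; see Lee, L\"onne and Rollenske \cite{LLR}. The following is a holomorphic form of Meyer's theorem.

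\vskip 3mm
\noindent{\bf Main Theorem II} (Th.~\ref{thmB}) \ Let $g\geq 27$. In Main Theorem I, the signature can be taken to be any sufficiently large integer congruent to $-\sum n_i$ modulo $4$. In particular, every sufficiently large multiple of $4$ is the signature of a Kodaira fibration of fiber genus $g$.
\vskip 3mm

{\bf (C)} \ Using the work of Siebert and Tian \cite{ST}, Auroux \cite{Au1} proved that a Lefschetz fibration of genus two over the sphere becomes holomorphic after fiber sum with a holomorphic one. He also gave a stable classification in every genus \cite{Au2}. These stabilizations add many singular fibers. On the other hand, many Lefschetz fibrations are not fiber sums of holomorphic ones \cite{BM}. We show that a stabilization is possible which adds no singular fiber.

\vskip 3mm
\noindent{\bf Main Theorem III} (Th.~\ref{thmC}) \ Every differentiable Lefschetz fibration of genus $g\geq 3$ over a closed oriented surface becomes isomorphic to a holomorphic one after fiber sum with a suitable surface bundle.

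\section{Curves on admissible surfaces}\label{s2}

This section contains the tool by which all our fibrations are produced.

In \S\ref{s21}, we replace $Y$ by a variety $T$ which carries a family of curves outside a subset of codimension two, and into which the base of any fibered surface embeds.

In \S\ref{s22}, we pass from a divisor on a surface over $T$ to an irreducible curve with controlled monodromy.

\subsection{A parameter space with small boundary}\label{s21}

Let $M_g[3]$ be the moduli space of curves with symplectic level $3$ structure. It is smooth and irreducible and carries a universal family. The group $\Lambda={\rm Sp}(2g,\bZ/3\bZ)$ acts on this family, and the stabilizer of a point is the automorphism group of the curve \cite[Chap.~XVI]{ACG}. Let $\widetilde Y$ be the normalization of $Y$ in the function field of $M_g[3]$. Let $V$ be the sum of four copies of the regular representation of $\Lambda$, and let $\bP(V)$ be the space of lines in $V$. We put
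$$T=(\widetilde Y\times \bP(V))/\Lambda,\qquad d=\dim T .$$
This is a normal projective variety over $Y$, and we fix a projective embedding of it.

Let $\partial T$ be the inverse image of $Y\setminus M_g$. Let $T_0$ be the image of the set of points of $M_g[3]\times\bP(V)$ with trivial stabilizer, and put $Z=T\setminus T_0$. For $0\leq h\leq (g+1)/2$, let $F_h\subset Z$ be the image of the set of $(x,[v])\in M_g[3]\times\bP(V)$ whose stabilizer is generated by an involution $\sigma$ of quotient genus $h$ with $\sigma v=v$.

\begin{lemma}\label{T}
{\rm (i)} $Z$ has codimension at least two. The variety $T_0$ is smooth and carries a family of smooth curves of genus $g$, whose monodromy $\pi_1(T_0)\to\Gamma_g$ is surjective.

\noindent{\rm (ii)} $F_h$ is smooth and irreducible. Near each of its points, $T$ is isomorphic to $\bC^a\times(\bC^c/\pm1)$ with $a,c\geq 2$, and both $Z$ and $F_h$ correspond to $\bC^a\times\{0\}$.
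\end{lemma}

\begin{proof}
The set $\partial T$ has codimension two, and every eigenspace in $V$ of a non-trivial element of $\Lambda$ has codimension at least two. The universal family descends to the free quotient $T_0$. This quotient is also the quotient by $\Gamma_g$ of a connected open subset of the product of Teichm\"uller space and $\bP(V)$. This proves (i).

The local form in (ii) is obtained by linearizing $\sigma$. The involutions of quotient genus $h$ form one conjugacy class in $\Gamma_g$, and the fixed set of each in Teichm\"uller space is a connected manifold (cf.\ \cite{Br}). Hence $F_h$ is connected, and so irreducible.
\end{proof}

\begin{lemma}\label{lift}
Let finitely many fibered surfaces be given. Their bases have pairwise disjoint embeddings into $T$ such that each $f:X\to B$ and its embedding $w$ satisfy the following.

\noindent{\rm (i)} $w(B)\not\subset Z$, and over $w^{-1}(T_0)$ the family $f$ is induced from $T_0$.

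\noindent{\rm (ii)} If $f$ has no singular fiber, then $w(B)\subset T_0$.

\noindent{\rm (iii)} If $f^{-1}(b)$ is an involution fiber of quotient genus $h$, then $w(b)\in F_h$. The coordinates $(u_1,\dots,u_a,v_0,\dots,v_{c-1})$ in Lemma \ref{T} {\rm (ii)} can be chosen so that $w(B)$ is the image of the $v_0$-axis.
\end{lemma}

\begin{proof}
Let $\pi:\widetilde B\to B$ be the branched $\Lambda$-covering given by the level structures on the smooth fibers. It may be disconnected, and it maps equivariantly to $\widetilde Y$. Take a line bundle $L$ of large degree on $B$ and a general section $v$ of $(\pi_*\cO_{\widetilde B}\otimes V)^\Lambda\otimes L$. Since $\dim V^\Lambda=4$, the invariant components of $v$ embed $B$ into $\bP^3$, and the curves in $\bP^3$ obtained from the different fibrations are disjoint. Thus $v$ defines an equivariant map $\widetilde B\to\bP(V)$, and the resulting maps $w:B\to T$ are disjoint embeddings.

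Over a smooth fiber the value of $v$ is arbitrary, and the values which lead into $Z$ form a set of codimension at least two. This gives (i) and (ii).

In (iii), a point of $\widetilde B$ over $b$ has stabilizer $\langle\sigma\rangle$ and a local coordinate $s$ with $\sigma(s)=-s$. We have $v=v^+(s^2)+s\,v^-(s^2)$, where $v^\pm(0)$ are general vectors of the $(\pm1)$-eigenspaces of $\sigma$. The stabilizer of $[v^+(0)]$ is exactly $\langle\sigma\rangle$, so $w(b)\in F_h$. As $v^-(0)\neq0$, the image of $\widetilde B$ is locally a smooth invariant curve on which $\sigma$ acts non-trivially. An equivariant change of coordinates makes it the $v_0$-axis.
\end{proof}

\subsection{A Bertini theorem with prescribed monodromy}\label{s22}

\begin{definition}\label{adm}
An {\em admissible surface} is an irreducible normal projective surface $S$ with a finite morphism $\varphi:S\to T$ such that $\varphi(S)\not\subset Z$ and $\varphi^{-1}(\partial T)$ is finite.
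\end{definition}

For such a surface we put $S_0=S_{\rm reg}\cap\varphi^{-1}(T_0)$. Let $R=\bigcup R_j$ be the union of the irreducible curves in $S\setminus S_0$. Any branch of a curve in $S$ which is not contained in $R$ has a monodromy. Since a general point of $R_j$ lies over $M_g$, the monodromy around $R_j$ has finite order, which we denote by $e_j$.

We call a finite set $P\subset S$ {\it adapted} if it contains the singular points of $S$ and of $R$ and the isolated points of $S\setminus S_0$, and if it meets every $R_j$.

\begin{lemma}\label{ci}
Let $W\subset T$ be the union of the curves in Lemma \ref{lift}. There is an admissible surface $S$ such that $R$ is empty, $\pi_1(S_0)\to\Gamma_g$ is surjective, and $W$ lifts to a curve in $S$ with $W\cap T_0\subset S_0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the intersection of $d-2$ general hypersurfaces of large degree containing $W$. These hypersurfaces define an embedding of $T\setminus W$. By Bertini's theorem, $\Sigma$ is an irreducible surface, smooth on $T_0\setminus W$, and $\Sigma\cap Z$ is finite. It is also smooth along $W\cap T_0$, because $d-2$ general sections of the twisted conormal bundle, which has rank $d-1$, are dependent only in codimension two. Let $S$ be the normalization of $\Sigma$. By the Lefschetz theorem for general hyperplane sections of smooth quasi-projective varieties \cite{GM}, $\pi_1(S_0\setminus W)$ surjects onto $\pi_1(T_0\setminus W)$, and hence onto $\Gamma_g$.
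\end{proof}

The use of generalized Jacobians in the next proof follows an idea familiar from Moret-Bailly's work on Skolem problems \cite{MB}.

\begin{prop}\label{bertini}
Let $S$ be an admissible surface, $P$ an adapted set, and $H$ a very ample divisor on $S$. Let $D$ be a Weil divisor which has no $R_j$ as a component, and which is reduced and effective (possibly zero) near $P$. Put
$$d_j=\sum_{x\in R_j\setminus P}(D\cdot R_j)_x ,$$
and assume that $e_j\mid d_j$ or $e_j=2$ for each $j$. Then, for every sufficiently large $m$ divisible by all $e_j$, there is a fibered surface $f$ with $\lambda(f)=\lambda\cdot(D+mH)$ whose singular fibers are exactly the following:

\noindent{\rm (a)} for each branch of $D$ at a point of $P$ with non-trivial monodromy, one fiber with that monodromy;

\noindent{\rm (b)} for each $j$ with $e_j\nmid d_j$, one involution fiber.
\end{prop}

\begin{proof}
We may assume that $H$ is effective and misses $P$. Let $\cL=\cO_S(D)$, let $s_D$ and $s_H$ be the canonical rational sections of $\cL$ and $\cO_S(H)$, and let $\fm$ be the ideal of $P$.

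\medskip
{\it Step 1} \quad We show that there is an $N$ with the following property. If $s$ is a section of $\cL$ near $P$ with $s-s_D\in\fm^N\cL$, then the branches of ${\rm div}(s)$ at $P$ correspond bijectively to those of $D$, with the same monodromies.

Take a resolution $\widehat S\to S$ which is an isomorphism outside $P$, such that the reduced inverse image $E$ of $P$ is a divisor and $E\cup\widehat R\cup\widehat D$ has normal crossings near $E$. Here hats denote strict transforms. Regard the sections of $\cL$ as rational functions, so that $s_D=1$. Since $\cL$ is coherent, their poles along $E$ have bounded order. For large $N$, the sections of $\fm^N\cL$ therefore lie in $\cO(\widehat D-E)$.

Then $s$ is a section of $\cO(\widehat D)$ with the same restriction to $E$ as $s_D$. Its zero curve meets $E$ transversally at the same points as $\widehat D$. These are smooth points of $E\cup\widehat R$, so the small loops on corresponding branches are homotopic in $S_0$.

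\medskip
{\it Step 2} \quad We prescribe the restriction to $R$. On the normalization $\widetilde R=\coprod\widetilde R_j$, choose an effective divisor $\fn$ whose support is the inverse image of $P$, so large that $\cO_{\widetilde R}(-\fn)\subset\fm^N\cO_R$. Choose $x_j\in R_j\setminus P$. Put $\varepsilon_j=0$ if $e_j\mid d_j$, and $\varepsilon_j=1$ otherwise. The divisor
$$(D+mH)|_{R_j\setminus P}-\varepsilon_jx_j$$
has large degree, and this degree is divisible by $e_j$.

The classes of degree zero modulo $\fn$ on $\widetilde R_j$ form the generalized Jacobian, which is a connected commutative algebraic group \cite[Chap.~V]{Se}, and hence is divisible. By the Riemann--Roch theorem, every class of large degree contains an effective divisor prime to $\fn$. So there are a rational function $\chi$ on $\widetilde R$ with $\chi\equiv1 \pmod{\fn}$ and effective divisors $A_j$ on $R_j\setminus P$ such that
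\begin{equation}\label{contact}
{\rm div}(\chi)+(D+mH)|_{R_j\setminus P}=e_jA_j+\varepsilon_jx_j\qquad\text{on }\widetilde R_j .
\end{equation}
Near a point $p\in P\cap R$, the function $\chi$ is the restriction of some $\chi_p\in1+\fm^N$. For $p\in P\setminus R$ we put $\chi_p=1$. Let $\cI=\fm^N\cI_R$. The section $\chi s_Ds_H^m$ on $R\setminus P$ and the sections $\chi_ps_Ds_H^m$ patch to a global section of $\cL(mH)/\cI\cL(mH)$.

\medskip
{\it Step 3} \quad For large $m$, the sheaf $\cI\cL(mH)$ has no first cohomology and is globally generated, and its sections embed $S\setminus(R\cup P)$. Hence the section of Step 2 lifts to $H^0(S,\cL(mH))$. Let $D'$ be the divisor of a general lift. It contains no $R_j$, so it is reduced and irreducible by Bertini's theorem. It is smooth at the finitely many points of $D'\cap R\setminus P$, because there the derivative of the lift in the direction normal to $R$ is arbitrary.

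Let $f$ be the fibered surface induced on the normalization of $D'$. The fibers over $S\setminus(R\cup P)\subset S_0$ are smooth. At a point $x\in R_j\setminus P$, the monodromy is the $(D'\cdot R_j)_x$-th power of the monodromy around $R_j$. Thus (\ref{contact}) gives (b). Step 1 gives (a), and $\lambda(f)=\lambda\cdot D'$.
\end{proof}

From now on, singular fibers are regarded as the same when they have the same monodromy. A congruence modulo $Q$ between rational numbers means that their difference lies in $Q\bZ$.

\begin{coro}\label{merge}
Let $f_1,\dots,f_r$ be fibered surfaces and $Q$ a positive integer. There is a fibered surface $f$ whose singular fibers are exactly those of $f_1,\dots,f_r$ taken together, and such that $\lambda(f)\equiv\sum\lambda(f_i)\pmod Q$.
\end{coro}

\begin{proof}
Apply Proposition \ref{bertini} to the surface of Lemma \ref{ci}, with $P=S\setminus S_0$, $D=W$ and $m\,\lambda\cdot H\in Q\bZ$.
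\end{proof}

\section{Removal of involution fibers}\label{s3}

We show that involution fibers can be removed as soon as $\lambda(f)$ is an integer.

In \S\ref{s31}, we cancel two involution fibers of the same quotient genus. For this we put both of them on one curve $R_j$ of an admissible surface.

In \S\ref{s32}, we compare different quotient genera by means of isotrivial fibrations.

\subsection{Cancellation along an equisymmetric stratum}\label{s31}

\begin{prop}\label{pair}
Suppose that $f$ has two involution fibers of the same quotient genus $h$, and let $Q$ be a positive integer. There is a fibered surface $f'$ whose singular fibers are exactly the remaining singular fibers of $f$, and such that $\lambda(f')\equiv\lambda(f)\pmod Q$.
\end{prop}

\begin{proof}
Let $W\subset T$ be given by Lemma \ref{lift}, and let $w_1,w_2\in W\cap F_h$ correspond to the two fibers. Let $F$ be the closure of $F_h$. It has dimension $a$ and codimension $c$.

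\medskip
{\it Step 1} \quad For large $k$, choose general sections
$$\alpha_1,\dots,\alpha_{a-1}\in H^0(\cI_W(k)),\qquad \beta_1,\dots,\beta_{c-1}\in H^0(\cI_{W\cup F}(k)).$$
Let $\Sigma$ be the zero set of these $d-2$ sections. By Bertini's theorem, $\Sigma\setminus(W\cup F)$ is an irreducible surface which meets $Z$ in a finite set. The set $\Sigma\cap F$ is cut out on $F$ by the $\alpha_i$ alone. Since $W\cap F$ is finite, it is an irreducible curve which meets $F\setminus F_h$ in a finite set. Every component of $\Sigma$ has dimension at least two. Hence $\Sigma$ is irreducible, and its normalization $S$ is admissible.

\medskip
{\it Step 2} \quad Blow up the open subset $T_0\cup F_h$ of $T$ along $F_h$. The result is smooth, and the exceptional divisor $E$ is a $\bP^{c-1}$-bundle over $F_h$. Let $\widehat\Sigma$ be defined in it by the $\alpha_i$ and the $\beta_i/t$, where $t$ is a local equation of $E$. Over $F_h\setminus W$, the sections $\beta/t$ with $\beta\in H^0(\cI_{W\cup F}(k))$ embed $E$. So the part $R^\circ$ of $\widehat\Sigma\cap E$ lying over $F_h\setminus W$ is an irreducible curve.

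Use the coordinates of Lemma \ref{lift} (iii) at $w_\nu$ ($\nu=1,2$). The blow-up has the coordinates
$$u_1,\dots,u_a,\qquad t=v_0^2,\qquad y_j=v_j/v_0\quad(1\leq j\leq c-1).$$
The strict transform $\widehat W$ of $W$ is the $t$-axis; let $\widehat w_\nu$ be its origin. The ideal $\cI_W$ is generated by the $u_l$ and the $v_iv_j$ with $(i,j)\neq(0,0)$. The ideal $\cI_{W\cup F}$ is generated by the $u_lv_0^2$ and the same $v_iv_j$. Therefore, at $\widehat w_\nu$, the $d\alpha_i$ are general combinations of the $du_l$, and the $d(\beta_i/t)$ are general combinations of the $du_l$ and the $dy_j$.

It follows that $\widehat\Sigma$ is a smooth surface at $\widehat w_\nu$. Moreover, $\widehat\Sigma\cap E$ is a smooth curve there, it is transversal to $\widehat W$, and it is immersed into $F$. In particular, $\widehat w_\nu$ lies in the closure of $R^\circ$ and is isolated in its fiber over $\Sigma$.

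\medskip
{\it Step 3} \quad By Zariski's main theorem, the open part of $\widehat\Sigma$ which is smooth and quasi-finite over $\Sigma$ is an open subset of $S$. It contains $\widehat w_1$ and $\widehat w_2$, and hence almost all points of $R^\circ$ and of $\widehat W$. Thus $W$ lifts to a curve $D\subset S$ which meets one and the same component $R_1$ of $R$ transversally at $\widehat w_1$ and $\widehat w_2$. These are smooth points of $S$ and of $R$, and $e_1=2$.

Choose an adapted set $P$ which contains all points of $D\setminus S_0$ except $\widehat w_1$ and $\widehat w_2$, and does not contain these two. Then $d_1=2$, and $d_j=0$ for any other $j$. Proposition \ref{bertini} gives $f'$.
\end{proof}

\subsection{Relations given by Klein four-groups}\label{s32}

We call an involution fiber of quotient genus $h$ {\it even} or {\it odd} according to the parity of $g-h$.

\begin{lemma}\label{parity}
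If every singular fiber of $f$ is a Lefschetz fiber or an involution fiber, then $2\lambda(f)$ is an integer with the same parity as the number of odd involution fibers.
\end{lemma}

\begin{proof}
Take a double covering of the base which is branched at all involution fibers, and otherwise only at smooth fibers. The pull-back of $f$ has a stable model, whose Hodge line bundle has degree $2\lambda(f)$. The covering involution acts on this line bundle. It acts by $(-1)^{g-h}$ over an involution fiber of quotient genus $h$, and trivially over the other branch points. The degree of an equivariant line bundle on a double covering is congruent modulo $2$ to the number of fixed points at which the action is $-1$.
\end{proof}

\begin{theorem}\label{remove}
Suppose that every singular fiber of $f$ is a Lefschetz fiber or an involution fiber, and that $\lambda(f)\in\bZ$. For every positive integer $Q$, there is a holomorphic Lefschetz fibration $f'$ with the same Lefschetz fibers as $f$ and with $\lambda(f')\equiv\lambda(f)\pmod Q$.
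\end{theorem}

\begin{proof}
Write $g+1=2J+\varepsilon$ with $\varepsilon\in\{0,1\}$, and put $M=J+1-\varepsilon$. We index an involution of quotient genus $h$ by $j=J-h\in\{0,\dots,J\}$. It has $2(2j+\varepsilon)$ fixed points, and it is even if and only if $j\equiv M\pmod2$.

Suppose that $j_1,j_2,j_3\in\{0,\dots,J\}$ satisfy
\begin{equation}\label{triple}
j_1+j_2+j_3=M-2h_0,\qquad h_0\in\bZ_{\geq0}.
\end{equation}
Let $G=\{1,\sigma_1,\sigma_2,\sigma_3\}$ be a Klein four-group, and put $r_i=2j_i+\varepsilon$. The $r_i$ have the same parity, so a curve of genus $h_0$ has a $G$-covering $C$ with $r_i$ branch points of monodromy $\sigma_i$. We can take $C$ connected. This is clear for $h_0\geq1$. For $h_0=0$, at least two $r_i$ are positive, since $r_i\leq g+1$ and $\sum r_i=g+3$. By the Hurwitz formula, $C$ has genus $g$ and $\sigma_i$ has index $j_i$.

Let $G$ act faithfully on $\bP^1$. Then $(C\times\bP^1)/G\to\bP^1/G$ defines a fibered surface with $\lambda=0$. Its singular fibers are three involution fibers, of indices $j_1,j_2,j_3$.

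Consider the $\bZ/2\bZ$-vector space with basis $[0],\dots,[J]$, modulo the relations $[j_1]+[j_2]+[j_3]=0$ for the triples (\ref{triple}). If $j\equiv M \pmod 2$, the triple $(j,\frac{M-j}2,\frac{M-j}2)$ gives $[j]=0$. Otherwise $j\leq M-1$, and the triple $(j,0,1)$ gives $[j]=[0]+[1]$. By Lemma \ref{parity}, the involution fibers of $f$ have sum zero in this quotient.

Hence we can combine $f$ with some of the above isotrivial fibrations, by Corollary \ref{merge}, so that each index occurs an even number of times. Repeated use of Proposition \ref{pair} then removes all involution fibers.
\end{proof}

\section{Two-parameter degenerations with one node}\label{s4}

We construct the following local objects for all $g\geq3$ and all types.

\begin{definition}\label{model}
A {\em local model of type $i$} consists of a small ball $U\subset\bC^2$ about $0$, a reduced curve $\ell\subset U$ through $0$, and a holomorphic family of smooth curves of genus $g$ over $U\setminus\ell$, with the following properties.

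\noindent{\rm (i)} The moduli map extends holomorphically to $U\to Y$, and the inverse image of $Y\setminus M_g$ is $\{0\}$.

\noindent{\rm (ii)} The monodromy around each component of $\ell$ has order at most two.

\noindent{\rm (iii)} There is an irreducible curve germ $\gamma\not\subset\ell$ at $0$ whose monodromy is the right-handed Dehn twist of type $i$.
\end{definition}

In \S\ref{s41}, we treat the types $i\geq2$, and the type $0$ for $g\geq4$. The type $1$ is treated in \S\ref{s42}, and the remaining case in \S\ref{s43}.

The three constructions end in the same way. We find a smooth surface $\cN$, a smooth curve $E\subset\cN$, and a group acting on the pair. The quotient is smooth near the image $\overline E$ of $E$, and $\overline E$ is a smooth rational curve with $\overline E^{\,2}=-1$. The quotient maps to $Y$, with $\overline E$ going to one boundary point and the rest going into $M_g$. Blowing down $\overline E$ gives the ball $U$ and the property (i).

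\subsection{Cross-gluing along a slit}\label{s41}

Let $\cH$ be the upper half plane, and let
$$\Delta=\langle x_1,\dots,x_5\mid x_1^2=\dots=x_5^2=x_1\cdots x_5=1\rangle$$
be a cocompact Fuchsian group. The orbifold $\cH/\Delta$ is $\bP^1$ with five points of order two, and it has Euler number $-1/2$. We choose $\Delta$ so that no non-trivial automorphism of $\bP^1$ preserves the set of these five points.

For $n\geq1$, let $G_n=\langle\rho,\tau\mid\rho^{2n}=\tau^2=(\tau\rho)^2=1\rangle$ be the dihedral group of order $4n$. We define a surjection $\theta_n:\Delta\to G_n$ by
$$(x_1,\dots,x_5)\longmapsto(\rho^n,\ \tau,\ \tau\rho,\ \tau\rho,\ \tau\rho^n).$$
Its kernel is torsion free, and $C_n=\cH/\ker\theta_n$ is a curve of genus $n+1$ with an action of $G_n$. The non-trivial elements with fixed points are the conjugates of the $\theta_n(x_k)$. In particular,
\begin{equation}\label{free}
\rho^k\ \text{has no fixed point on $C_n$ for }0<k<n .
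\end{equation}

\begin{lemma}\label{slit}
Let $X_0$ be a closed Riemann surface, not necessarily connected, and let $\theta:\Delta\to{\rm Aut}(X_0)$ be a homomorphism. Let $u_1,u_2:\cH\to X_0$ be universal coverings of components of $X_0$, whose images together cover $X_0$. Assume that $u_1(z)\neq u_2(z)$ for all $z$, and that
$$\{u_1\circ x,\ u_2\circ x\}=\{\theta(x)\circ u_1,\ \theta(x)\circ u_2\}\qquad(x\in\Delta).$$
Then there is a local model whose genus and type are those of the nodal curve $X_0/(u_1(z)\sim u_2(z))$.
\end{lemma}

\begin{proof}
Since $\Delta$ is cocompact, $u_1$ and $u_2$ are injective with disjoint images on all hyperbolic disks of some fixed radius. Let $\cN\subset{\rm Sym}^2\cH$ consist of the pairs $\{a,b\}$ whose distance is less than a sufficiently small constant. It has the coordinates $e=(a+b)/2$ and $t=(a-b)^2/4$. Let $E=\{t=0\}$.

For $\{a,b\}\in\cN$, cut $X_0$ along the two images of the geodesic segment $[a,b]$, and glue the banks crosswise. In holomorphic terms, we take a small disk $D$ containing $a$ and $b$, and replace $u_1(D)\cup u_2(D)$ by the double covering
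$$w^2=(z-e)^2-t\qquad(z\in D).$$
Over a collar of $\partial D$ this covering has two sheets, which are attached by $u_1$ and $u_2$. The result does not depend on $D$ or on the order of the sheets, up to a unique isomorphism which is the identity outside the disks. So we obtain a holomorphic family of stable curves over $\cN$, on which $\Delta$ acts through $\theta$.

The fibers over $\cN\setminus E$ are smooth. The fibers over $E$ all have normalization $X_0$, so $E$ is mapped to a point of $Y$. The equation $(z-e-w)(z-e+w)=t$ shows that an arc transversal to $E$ has a right-handed Dehn twist as its monodromy.

In suitable coordinates, an elliptic element of $\Delta$ acts by $(e,t)\mapsto(-e,t)$. Hence $\cN/\Delta$ is smooth. The family descends to the complement of five curves transversal to $\overline E$, and the monodromy around these has order at most two. The normal bundle of $E$ is equivariantly the square of its tangent bundle, so $\overline E^{\,2}=2\cdot(-1/2)=-1$. A general transversal arc gives $\gamma$.
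\end{proof}

\begin{prop}\label{m1}
A local model of type $i$ exists for $2\leq i\leq g/2$. A local model of type $0$ exists for $g\geq4$.
\end{prop}

\begin{proof}
For $i\geq2$, apply Lemma \ref{slit} to $X_0=C_{i-1}\sqcup C_{g-i-1}$, with $\theta=(\theta_{i-1},\theta_{g-i-1})$ and the two quotient maps.

For the type $0$ and $g\geq5$, take $X_0=C_{g-2}$ with its quotient map $u$, and put $u_1=\rho\circ u$, $u_2=\rho^{-1}\circ u$. The set $\{\rho,\rho^{-1}\}$ is invariant under conjugation, and $\rho^2$ has no fixed point by (\ref{free}).

For $g=4$, let $\epsilon_1,\epsilon_2,\epsilon_3$ be a basis of $(\bZ/2\bZ)^3$, and let $\theta$ send $(x_1,\dots,x_5)$ to $(\epsilon_1,\epsilon_1,\epsilon_2,\epsilon_3,\epsilon_2+\epsilon_3)$. Then $X_0=\cH/\ker\theta$ has genus $3$, and $\sigma=\epsilon_1+\epsilon_2$ has no fixed point on it. Take $u_1=u$ and $u_2=\sigma\circ u$.
\end{proof}

\subsection{Elliptic tails}\label{s42}

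\begin{prop}\label{m2}
A local model of type $1$ exists for every $g\geq3$.
\end{prop}

\begin{proof}
{\it Step 1} \quad Put $n=g-2$ and $C=C_n$. If $n\geq2$, then $C$ is not hyperelliptic. Indeed, the hyperelliptic involution would descend to $C/G_n$, so it would belong to $G_n$ by our choice of $\Delta$. Being central, it would equal $\rho^n$. But $\rho^n$ has $2n$ fixed points, not $2n+4$. Thus $C$ is non-hyperelliptic or has genus two, and in both cases the period map of its Kuranishi space is an immersion \cite{OS}.

\medskip
{\it Step 2} \quad Fix an elliptic curve $C'$ and a level $3$ structure on $A={\rm Jac}(C)\times C'$. Let $M_g^{ct}[3]$ be the moduli space of stable curves of compact type with level $3$ structure. It is a manifold which carries a universal family, and it is locally a Kuranishi space. Attach the origin of $C'$ to a variable point of $C$. The resulting stable curves form a curve $E\cong C$ in $M_g^{ct}[3]$. The group $G'=G_n\times\{\pm1\}$, where $-1$ acts on $C'$, is a subgroup of $\Lambda$ which preserves $E$. The period map $\Pi:M_g^{ct}[3]\to A_g[3]$ is equivariant and sends $E$ to the point $[A]$.

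By Step 1, the products of the Jacobians of small deformations of $C$ and $C'$ form a smooth $G'$-invariant germ $K\subset A_g[3]$ of dimension $3g-5$. By averaging, we obtain a $G'$-equivariant holomorphic retraction $r$ of a neighborhood of $[A]$ onto $K$. Near $E$, the boundary divisor of $M_g^{ct}[3]$ is the family of the deformations of $C$ over $K$, and the restriction of $r\circ\Pi$ to it is the projection of this family. This restriction is a submersion. Hence
$$\cN=(r\circ\Pi)^{-1}([A])$$
is a smooth $G'$-invariant surface near $E$, which meets the boundary transversally along $E$.

\medskip
{\it Step 3} \quad The normal bundle of $E$ in $\cN$ is that of the boundary divisor, namely $T_C\otimes T_0C'$ \cite[Chap.~XI]{ACG}. So $E^2=-2n$. The element $-1\in G'$ fixes $E$ pointwise and acts by $-1$ in the normal direction. In suitable coordinates $(e,t)$ with $E=\{t=0\}$, the stabilizer of a point of $E$ therefore consists either of the two maps $(e,\pm t)$ or of the four maps $(\pm e,\pm t)$. Thus $\cN/G'$ is smooth near $\overline E=C/G_n\cong\bP^1$, and
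$$\overline E^{\,2}=\frac{(2E)^2}{|G'|}=\frac{-8n}{8n}=-1 .$$
The universal family descends to the image of the free locus, and (ii) holds. For $\gamma$ we take the image of a general arc in $\cN$ transversal to $E$. The coordinate $e$ is a local parameter on this arc, so the arc is mapped injectively, and (iii) holds.
\end{proof}

\subsection{The non-separating node in genus three}\label{s43}

\begin{prop}\label{m3}
For $g=3$, a local model of type $0$ exists.
\end{prop}

\begin{proof}
{\it Step 1} \quad Let $C$ be a general curve of the form $y^2=\prod_{k=1}^3(x^2-a_k^2)$. Then $G={\rm Aut}(C)$ is a Klein four-group. Let $w_k=(a_k,0)$. The theta characteristic $\kappa=w_1+w_2-w_3$ is $G$-invariant and not effective. Hence
$$E=\{p-\kappa\mid p\in C\}\subset A={\rm Jac}(C)$$
is a symmetric theta divisor which does not contain $0$. It is $G$-invariant, and equivariantly isomorphic to $C$.

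We recall the partial compactification of $A_3$ \cite[\S1]{Mu}. Fix a period matrix $\tau_0$ of $C$, consider the matrices
$$\begin{pmatrix}\tau_0&z\\ {}^tz&w\end{pmatrix}\qquad({\rm Im}\,w\gg0),$$
and put $q=e^{2\pi iw}$. Modulo the integral Heisenberg group, the pairs $(z,q)$ form a punctured neighborhood of the zero section in the line bundle $\cM=\cO_A(-2E)$. The group $G$ acts linearly on $\cM$, and trivially on the fiber over $0$. The map to $A_3$ is $G$-invariant. Since $Y$ is the Satake compactification of $A_3$, this map extends to a map into $Y$ which contracts the zero section.

Let $\cN$ be a small invariant neighborhood of the zero section $E$ in $\cM|_E$. As $0\notin E$, the natural action of $G$ on $\cO_A(-E)^{\otimes2}$ is also trivial over $0$, so it coincides with the above action. An involution therefore acts trivially on the fiber over each of its fixed points. It follows that $\cN/G$ is smooth, that $\overline E=C/G\cong\bP^1$, and that $\overline E^{\,2}=\frac14\deg\cM|_E=-1$.

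\medskip
{\it Step 2} \quad The Torelli map extends to a proper surjection from $\overline M_3$ onto the Voronoi compactification of $A_3$ \cite{Na}. The stable curves over the boundary point $(z,0)$ with $z\neq0$ are the curves $C/(p\sim p')$ with $p-p'=z$. So each point of $\cN\setminus E$ is the Jacobian of a smooth curve close to one of these nodal curves. The automorphism group of this smooth curve embeds into that of the nodal curve, and hence into $G$.

Every $\alpha\in G\setminus\{1\}$ has a fixed point on $C$. So the irreducible curve $\{p-\alpha(p)\}$ passes through $0$ and differs from $E$. For a general $z=p-p'\in E$, the curve $C/(p\sim p')$ therefore has no non-trivial automorphism, and the difference map $C\times C\to A$ is \'etale at $(p,p')$. Moreover, $q$ is a unit times the smoothing parameter of the node \cite[Chap.~III]{Fay}. Thus the periods $(\tau,z,q)$ are local coordinates on the Kuranishi space of this nodal curve.

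In particular, a general point of $\cN/G$ corresponds to a curve without automorphisms, and we can pull back the universal family from that part of $M_3$. The property (ii) holds because $G$ has exponent two. The fiber of $\cM$ over a general $z\in E$ gives $\gamma$.
\end{proof}

\section{From local models to fibered surfaces}\label{s5}

A local model is only an analytic germ, and a projective surface containing it may meet $\partial T$ along curves.

In \S\ref{s51}, we move the germ onto an admissible surface without changing its monodromy.

In \S\ref{s52}, we deduce Main Theorem I.

\subsection{Placing a local model on an admissible surface}\label{s51}

\begin{prop}\label{global}
For a given local model, there are an admissible surface $S$, a smooth point $o\in S$, and an isomorphism of analytic germs $(S,o)\cong(\bC^2,0)$ with the following property. Outside some curve germ, the family on $S$ and the family of the local model have the same monodromy representation.
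\end{prop}

\begin{proof}
{\it Step 1} \quad We lift the local model to $T$. The level structures define a $\Lambda$-covering of $U\setminus\ell$. It extends to a finite normal covering $\widetilde U\to U$, which maps equivariantly to $\widetilde Y$. Since $\widetilde U$ is Stein, there is an equivariant holomorphic map $v:\widetilde U\to V$ which has one invariant component equal to $1$, and which takes a general value at a chosen point over $\gamma\setminus\ell$. This gives a map $\Phi:U\to T$ which induces the given family, with $\Phi(\gamma)\not\subset Z$ and $\Phi^{-1}(\partial T)=\{0\}$.

We enlarge $\ell$ so that $\Phi^{-1}(Z)\subset\ell$, keeping $\gamma\not\subset\ell$. A reduced plane curve germ is finitely determined, so we may assume that $\ell$ is defined by a polynomial in the coordinates $x,y$.

\medskip
{\it Step 2} \quad We make $\Phi$ algebraic. In an affine chart of $T$, the inclusions $\Phi^{-1}(Z)\subset\ell$ and $\Phi^{-1}(\partial T)\subset\{0\}$ say that a power of the equation of $\ell$ lies in the ideal $\Phi^*\cI_Z$, and that powers of $x$ and $y$ lie in $\Phi^*\cI_{\partial T}$. Together with the equations of $T$, these are finitely many polynomial equations over $\bC[x,y]$ for the components of $\Phi$ and some auxiliary functions.

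By Popescu's theorem \cite{Po}, the regular $\bC[x,y]$-algebra $\bC\{x,y\}$ is a filtered limit of smooth ones. So there are a smooth morphism of varieties $p:M\to\bC^2$, a morphism $\Psi:M\to T$, and a holomorphic section $s$ of $p$ near $0$ such that
$$\Psi\circ s=\Phi,\qquad\Psi^{-1}(Z)\subset p^{-1}(\ell),\qquad\Psi^{-1}(\partial T)\subset p^{-1}(0).$$
Choose an algebraic surface in $M$ through $o=s(0)$ which is \'etale over $\bC^2$ at $o$. Near $o$ it is the graph of a section which is homotopic to $s$ through sections. Compactify this surface and resolve it away from $o$. We obtain a smooth projective surface $S_1$ and a morphism $\Phi_1:S_1\to T$. The point $o$ is isolated in $\Phi_1^{-1}(\partial T)$, and near $o$ the maps $\Phi$ and $\Phi_1$ from the complement of $\ell$ to $T_0$ are homotopic.

\medskip
{\it Step 3} \quad Let $q:T\to\bP^d$ be a general linear projection. It is finite, and it is \'etale at a general point of the surface $\Phi_1(S_1)$. Put $\psi=q\circ\Phi_1$ and $\Xi=q(\partial T)$. The pairs of distinct points in $\Phi_1(S_1)\times\partial T$ form a set of dimension $d$, and $d$ conditions are needed for $q$ to identify a given pair. So $q$ identifies only finitely many pairs, and $o$ is isolated in $\psi^{-1}(\Xi)$.

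We use Tougeron's form of the implicit function theorem \cite{To}, and include the argument. Take an affine chart of $T$ in $\bC^d\times\bC^r$ around $\Phi_1(o)$ in which $q$ is the first projection, and write $\Phi_1=(\psi,\eta)$. Choose polynomials $F=(F_1,\dots,F_r)$ vanishing on $T$, whose Jacobian matrix $F_\eta$ in the last $r$ variables is invertible at a general point of $\Phi_1(S_1)$. Choose a polynomial $G$ which vanishes on $Z$ and on the components of $\{F=0\}$ other than $T$, but not on $\Phi_1(S_1)$. Put
$$\delta=(G\det F_\eta)\circ\Phi_1 .$$
Then $\delta\not\equiv0$ and $\delta(o)=0$. There is a holomorphic matrix $A$ near $o$ with $(F_\eta\circ\Phi_1)A=\delta I$.

Let $k$ be any holomorphic germ at $o$ with values in $\bC^d$, and let $0\leq\tau\leq1$. By Taylor's formula,
$$F(\psi+\tau\delta^4k,\ \eta+\delta^2\xi)=\delta^2(F_\eta\circ\Phi_1)\,\xi+\delta^4\Theta ,$$
where $\Theta$ is a polynomial in $\tau$ and $\xi$ with holomorphic coefficients. The right-hand side vanishes if $\xi+\delta A\Theta=0$. Since $\delta(o)=0$, this equation has a holomorphic solution $\xi_\tau$ near $o$, which depends continuously on $\tau$. The map $(\psi+\tau\delta^4k,\eta+\delta^2\xi_\tau)$ is congruent to $\Phi_1$ modulo $\delta^2$, so it pulls back $G\det F_\eta$ to a unit times $\delta$. Hence it sends $\{\delta\neq0\}$ into $T_0$. We have proved the following.

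\medskip
\noindent{\bf Claim} \ Every germ $\psi'$ at $o$ with $\psi'\equiv\psi\pmod{\delta^4}$ lifts to a germ $\Phi'$ with values in $T$, such that $\Phi'$ and $\Phi_1$ are homotopic as maps from $\{\delta\neq0\}$ to $T_0$.

\medskip
{\it Step 4} \quad We choose $\psi'$ globally. Let $D_\delta$ be the effective divisor on $S_1$ consisting of the components of ${\rm div}(\delta)$ through $o$, with their multiplicities, and let $s_\delta$ be its canonical section. Write $\psi=[{\bf x}]$, where ${\bf x}$ is a $(d+1)$-tuple of sections of $L=\psi^*\cO(1)$. Take a sufficiently ample line bundle $L'$, a section $u$ of $L'$ with $u(o)\neq0$, and a general $(d+1)$-tuple ${\bf h}$ of sections of $L\otimes L'(-4D_\delta)$. Put
$$\psi'=[\,u\,{\bf x}+s_\delta^4\,{\bf h}\,].$$
This rational map satisfies the assumption of the Claim. Its base locus is the finite set $D_\delta\cap\{u=0\}$. Let $S_2\to S_1$ be a resolution of the base locus.

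We check that $\psi'(S_2)\cap\Xi$ is finite. Outside $D_\delta$, only finitely many points are mapped into $\Xi$, because ${\bf h}$ is general and $\Xi$ has codimension two. On a component of $D_\delta$ we have $\psi'=\psi$. This component passes through $o$, so it is not mapped into $\Xi$. Finally, the exceptional curves over a base point $z$ are mapped into the line through the distinct points $[{\bf x}(z)]$ and $[{\bf h}(z)]$. This line is not contained in $\Xi$, because ${\bf h}(z)$ is general.

\medskip
{\it Step 5} \quad Let $S_3$ be the normalization of the component of $S_2\times_{\bP^d}T$ which contains the graph of $\Phi'$. This graph gives a point of $S_3$, again denoted by $o$, at which $S_3\to S_2$ is a local isomorphism. Let $S_3\to S\to T$ be the Stein factorization. By Step 4, $o$ is isolated in the inverse image of $\Xi$, and hence in its fiber over $T$. So $S_3\to S$ is a local isomorphism at $o$. The finite map $S\to\bP^d$ has image $\psi'(S_2)$, which meets $\Xi$ in a finite set. Therefore $S$ is admissible. The assertion on the monodromy follows from Step 2 and the Claim.
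\end{proof}

\subsection{Fibrations with prescribed singular fibers}\label{s52}

\begin{prop}\label{one}
For each type $i$, there is a fibered surface $f$ with $\lambda(f)\in\bZ$ which has one Lefschetz fiber of type $i$, and whose other singular fibers are involution fibers.
\end{prop}

\begin{proof}
By Propositions \ref{m1}, \ref{m2} and \ref{m3}, a local model of type $i$ exists. Let $(S,o)$ be given by Proposition \ref{global}. By Step 1 of the proof of Proposition \ref{bertini}, a change of the equation of $\gamma$ by terms of high order preserves its irreducibility and its monodromy. So we may assume that $\gamma$ is not contained in the curve germ excluded in Proposition \ref{global}.

Choose an adapted set $P$ which contains $o$ and another point of each $R_j$. Choose a rational function $\chi$ on $S$ which is regular at $o$ and agrees there with the equation of $\gamma$ to high order, and which is a unit at the other points of $P$. Put $D={\rm div}(\chi)$.

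No $R_j$ is a component of $D$. The divisor $D$ has exactly one branch at $P$, and the monodromy of this branch is the Dehn twist of type $i$. If $o\in R_j$, then $e_j\leq2$ by Definition \ref{model} (ii). If $o\notin R_j$, then $d_j$ is the degree of the divisor of $\chi|_{R_j}$, which is zero. Since $\lambda\cdot D=0$, Proposition \ref{bertini} with $m\,\lambda\cdot H\in\bZ$ gives $f$.
\end{proof}

\begin{theorem}\label{thmA}
For $g\geq3$ and any non-negative integers $n_0,\dots,n_{[g/2]}$, there is a holomorphic Lefschetz fibration of genus $g$ with exactly $n_i$ singular fibers of type $i$ for every $i$.
\end{theorem}

\begin{proof}
If all $n_i$ vanish, a product will do. Otherwise take $n_i$ copies of the fibration of Proposition \ref{one} for each $i$, combine them by Corollary \ref{merge}, and apply Theorem \ref{remove}.
\end{proof}

\section{Signatures and fiber sums}\label{s6}

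We now refine Theorem \ref{thmA} in two directions.

In \S\ref{s61}, we find two Kodaira fibrations for which the values of $\lambda$ are coprime, and use them to adjust the signature.

In \S\ref{s62}, we join the base to a Kodaira fibration by many necks, and use the necks to adjust the monodromy.

\subsection{Realization of signatures}\label{s61}

The following is an equivariant form of the construction of Kodaira \cite{Ko} and Atiyah \cite{At}. Dividing by $G_n$ makes $\lambda$ smaller, and it produces only involution fibers.

\begin{lemma}\label{cyclic}
Let $p\in\{2,3\}$. Let $I=-I$ be a non-empty set of $r$ integers with $\max I-\min I<n$. Let $a_j=a_{-j}$ $(j\in I)$ be positive integers prime to $p$, whose sum is divisible by $p$. Suppose that $g=pn+1+r(p-1)/2$. Then, for every positive integer $Q$, there is a fibered surface $f$ of genus $g$ without singular fibers such that
$$\lambda(f)\equiv\frac{r(p^2-1)\,p^{2n+2}}{24}\pmod Q .$$
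\end{lemma}

\begin{proof}
Put $C=C_n$ and $G=G_n$. For $z\in C$, let $A_z=\sum_{j\in I}a_j\rho^j(z)$. The $r$ points of this divisor are distinct by (\ref{free}), and $\alpha(A_z)=A_{\alpha(z)}$ for $\alpha\in G$. The curve
$$B'=\{(z,L)\in C\times{\rm Pic}(C)\mid L^{\otimes p}\cong\cO(A_z)\}$$
is \'etale of degree $p^{2n+2}$ over $C$, and $G$ acts on it. Each $(z,L)$ defines a cyclic covering of $C$ of degree $p$ with $r$ branch points. This covering has genus $g$, and we obtain a $G$-invariant map $B'\to M_g$.

After a finite base change, these coverings form a smooth family. Its relative canonical class is the pull-back of $K_C+(1-\frac1p)\sum_j\Sigma_j$, where $\Sigma_j\subset C\times C$ is the graph of $\rho^j$ and $K_C$ is taken from the fiber factor. The graphs are disjoint, and $K_C\cdot\Sigma_j=-\Sigma_j^2=2n$. For a smooth family, $12\lambda$ is the square of the relative canonical class. Hence
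\begin{equation}\label{degB}
12\deg_{B'}\lambda=p\cdot r\Bigl(1-\frac1{p^2}\Bigr)\cdot2n\cdot p^{2n+2}.
\end{equation}

Let $K$ be the function field of a component of $B'/G$. The generic fiber of $(B'\times C)/G\to B'/G$ is a curve over $K$, with a divisor $A$ and a $K$-point $L$ of its Picard scheme. By Tsen's theorem, $L$ is represented by a line bundle. So the cyclic covering is defined over $K$, and it gives a fibered surface. On a small punctured disk in $B'$, the pull-back of this fibration differs from a smooth family only by a twist by the covering group $\bZ/p\bZ$. Therefore all its local monodromies have order dividing $2p$.

On each component of $B'/G$, make a base change of degree $p$ which is totally ramified at the singular fibers. We obtain finitely many fibered surfaces with only involution fibers. By (\ref{degB}), the sum of their invariants $\lambda$ is
$$\frac p{4n}\deg_{B'}\lambda=\frac{r(p^2-1)\,p^{2n+2}}{24},$$
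which is an integer. Now apply Corollary \ref{merge} and Theorem \ref{remove}.
\end{proof}

\begin{coro}\label{coprime}
For $g\geq27$, there are fibered surfaces $f_1,f_2$ of genus $g$ without singular fibers such that $\lambda(f_1)$ is positive and prime to $\lambda(f_2)$.
\end{coro}

\begin{proof}
First take $p=3$. We can write $g=3n+1+r$ with $r\in\{3,5,7\}$ and $n\geq r$. Let $I=\{j\mid |j|\leq(r-1)/2\}$. Put $a_j=1$, except that $a_0=2$ if $r=5$, and $a_{\pm1}=2$ if $r=7$. The number in Lemma \ref{cyclic} is $3^{2n+1}r$. Taking $Q=2$, we obtain $f_1$ with $\lambda(f_1)$ odd, and hence positive.

Next take $p=2$ and all $a_j=1$. Let $I=\{\pm1\}$ if $g=2n+2$, and $I=\{\pm1,\pm2\}$ if $g=2n+3$. The number in Lemma \ref{cyclic} is $2^{2n-1}r$, which is a power of $2$. Taking $Q=\lambda(f_1)$, we obtain $f_2$.
\end{proof}

\begin{theorem}\label{thmB}
Let $g\geq27$, and let $n_0,\dots,n_{[g/2]}$ be non-negative integers. Every sufficiently large integer congruent to $-\sum n_i$ modulo $4$ is the signature of a holomorphic Lefschetz fibration of genus $g$ with exactly $n_i$ singular fibers of type $i$ for every $i$.
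\end{theorem}

\begin{proof}
Let $f_0$ be given by Theorem \ref{thmA}, and $f_1,f_2$ by Corollary \ref{coprime}. Lemma \ref{ci} puts their bases $W_0,W_1,W_2$ on an admissible surface $S$ with $R=\emptyset$. The curves $W_1$ and $W_2$ lie in $S_0$, so they miss the adapted set $P=S\setminus S_0$.

Choose integers $b_1,b_2$ with $b_1\lambda(f_1)+b_2\lambda(f_2)=1$. Since $S\to Y$ is not constant, there is a very ample $H$ for which $l=\lambda\cdot H$ is a positive integer. Apply Proposition \ref{bertini} to the finitely many divisors
$$D=W_0+k(b_1W_1+b_2W_2)\qquad(0\leq k<l).$$
For all large $m$, we obtain fibrations with the same singular fibers as $f_0$ and with $\lambda=\lambda(f_0)+k+ml$. Every sufficiently large integer has this form, and the assertion follows from (\ref{sign}).
\end{proof}

\subsection{Stabilization by surface bundles}\label{s62}

A differentiable Lefschetz fibration is assumed to have connected base and fibers, orientation-preserving charts at the critical points, at most one critical point in each fiber, and essential vanishing cycles. It is determined up to isomorphism by its monodromy representation \cite{Ma}. The handle sliding in Step 2 below is the one used in the stable classification of coverings of surfaces (cf.\ \cite{DT}).

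\begin{theorem}\label{thmC}
Let $f:X\to B$ be a differentiable Lefschetz fibration of genus $g\geq3$ over a closed oriented surface. There is a surface bundle of genus $g$ over a closed oriented surface whose fiber sum with $f$ is isomorphic to a holomorphic Lefschetz fibration.
\end{theorem}

\begin{proof}
Let $B$ have genus $b$, and let $f$ have $n$ critical points.

\medskip
{\it Step 1} \quad By Theorem \ref{thmA}, there is a holomorphic Lefschetz fibration $f_0$ with the same number of singular fibers of each type as $f$. Let $W\subset S$ be its base, placed on the surface of Lemma \ref{ci}. We use the notation of the proof of Proposition \ref{bertini}, with $D=W$ and $P=S\setminus S_0$.

For large $m$, a general curve $K\in|mH|$ is smooth, lies in $S_0$, and meets $W$ transversally in $k\geq4b+n+1$ points. By the Lefschetz theorem, $\pi_1(K)\to\Gamma_g$ is surjective. Let $s_K$ be the equation of $K$. Choose $s'\in H^0(\fm^N\cL(mH))$ which does not vanish on $W\cap K$. For small $\epsilon\neq0$, the section $s_Ds_K+\epsilon s'$ defines a smooth curve $B_\epsilon\subset\widehat S$. It is a smoothing of the nodal curve $\widehat W\cup K$, and it meets $E$ transversally at the same points as $\widehat W$.

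Hence $B_\epsilon$ is the base of a holomorphic Lefschetz fibration $f_\epsilon$. Each of the $k$ necks lies in a small ball of $S_0$. So, differentiably, $f_\epsilon$ is obtained from $f_0$ and the bundle over $K$ by forming fiber sums at $k$ pairs of points.

\medskip
{\it Step 2} \quad Drag the foot of one neck along a loop in $K$ which avoids the other feet. This changes the gluing map of that neck by the monodromy of the loop, and leaves the other gluing maps unchanged. Since $\pi_1(K)\to\Gamma_g$ is surjective, all choices of the $k$ gluing maps give isomorphic fibrations. We may also move the feet to any distinct regular values in $W$ and in $K$.

The complement of a disk of regular values in $B$ is a regular neighborhood of a graph. This graph has a central vertex, $2b$ loops, and $n$ edges ending at the critical values. We embed it into $B_\epsilon$ as follows. Put the central vertex in $K$, and lead its $4b+n$ half-edges through distinct necks, keeping their cyclic order. For an edge ending at a critical value, put the other foot of its neck next to a critical value of $f_0$ of the same type, using each critical value once. For a loop, put the other feet of its two necks next to each other, and join the two halves there.

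Now choose the gluing maps so that the monodromies along the loops and the vanishing cycles along the edges agree with those of $f$. This is possible because $\Gamma_g$ acts transitively on the curves of each type. Then the part of $f_\epsilon$ over a regular neighborhood of the graph is isomorphic to the complement of a neighborhood of a regular fiber in $X$. The remaining part has no singular fiber, and it is trivial over its single boundary circle. Capping it off gives the required surface bundle.
\end{proof}

\begin{remark}
{\rm (i)} Our proofs give no explicit bound for the genus of the base, or for the signature from which Theorem \ref{thmB} applies. In the differentiable case, one critical point is possible over every base of genus at least two \cite{KO}. We do not know whether this holds holomorphically.

{\rm (ii)} The condition $g\geq27$ is used only in Corollary \ref{coprime}. We do not know whether Theorem \ref{thmB} holds for all $g\geq3$.
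\end{remark}

\end{document}
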